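\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calV}{\mathcal V}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfB}{\mathsf B}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfV}{\mathsf V}
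\newcommand{\hG}{\widehat G}
\newcommand{\hH}{\widehat H}
\newcommand{\hT}{\widehat T}
\newcommand{\hB}{\widehat B}
\newcommand{\hh}{\widehat{\mathfrak h}}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\bW}{\breve W}
\newcommand{\Fl}{{\mathcal F\!\ell}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Vect}{\on{Vect}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}

\begin{document}

\title[The test function conjecture at the level of sheaves]{The test function conjecture for parahoric\\ local models at the level of sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the nearby cycles on parahoric local models, with their Galois action, in terms of the $L$-group, for all connected reductive groups over all non-archimedean local fields. This refines the theorem of Haines and Richarz, including its statement on integrality and independence of $\ell$, from alternating traces to the complex itself and its individual stalks.
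\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When a Shimura variety has parahoric level structure at $p$, the singularities of its reduction are studied on a local model, and their effect on cohomology is recorded by the complex of nearby cycles. The Langlands--Kottwitz method uses one invariant of this complex, its semi-simple trace of Frobenius. The test function conjecture of Haines and Kottwitz \cite{Hai14} describes that function in terms of the $L$-group. For local models it was proved by Haines and Richarz \cite{HR21}. Their tameness hypothesis in mixed characteristic was weakened in \cite{HR20} and removed by Ansch\"utz, Gleason, Louren\c co and Richarz \cite{AGLR}.

An alternating trace determines neither the individual cohomology sheaves nor the monodromy operator. In this paper we describe the complex itself, with its Galois action. There is no hypothesis on the group, the parahoric, the cocharacter or the local field.

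\subsection{Formulation of the main result}
Let $F$ be a non-archimedean local field with residue field $k=\mathbb F_q$ of characteristic $p$, Weil group $W_F$ and inertia group $I_F$. Fix a geometric Frobenius $\Phi\in W_F$, a prime $\ell\ne p$, an element $q^{1/2}$ of $\La=\bar{\mathbb Q}_\ell$, and a surjection $t_\ell\colon I_F\to\bbZ_\ell$. For $\ga=\Phi^n\ga_0$ with $\ga_0\in I_F$, put $|\ga|=q^{-n}$ and $t_\ell(\ga)=t_\ell(\ga_0)$.

Let $G$ be a connected reductive $F$-group, $\calG$ a parahoric model, and $\{\mu\}$ a conjugacy class of geometric cocharacters defined over a finite separable extension $E/F$. Let $M_{\{\mu\}}$ be the local model. It is the scheme of \cite{HR21} in equal characteristic and the v-sheaf of \cite{AGLR} in mixed characteristic; for the Pappas--Zhu models see Remark \ref{PZ}. Its generic fiber has dimension $d_\mu$ and carries the weight zero intersection complex $\IC_{\{\mu\}}$, which corresponds to the representation $V_{\{\mu\}}$ of ${}^LG_E$. Its special fiber lies in the affine flag variety $\Fl_\calG$.

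The theorem of \cite{HR21,AGLR} says that, up to the sign $(-1)^{d_\mu}$, the semi-simple trace of Frobenius on $\Psi_{M_{\{\mu\}}}(\IC_{\{\mu\}})$ is the central element of the parahoric Hecke algebra which acts on a representation $\pi$ by $\on{tr}(s(\pi)\,|\,V_{\{\mu\}}^{I_E})$, where $s(\pi)$ is the Satake parameter. After the Tate twist $(-d_\mu/2)$, this function is $\bbZ$-valued and independent of $\ell$.

Replacing $G$ by its adjoint group changes $M_{\{\mu\}}$ at most by a universal homeomorphism, cf.\ \cite[\S3]{HR23}, \cite[Prop 4.16]{AGLR}. So we lose nothing by taking $G$ \emph{adjoint}, and we do so. Then
\[
\hH:=\hG^{I_F}
\]
is connected and semi-simple. Let $\calN\subset\hh$ be its nilpotent cone, on which we let $W_F$ act by $\ga\cdot\xi=|\ga|^{-1}\ga(\xi)$. Let $\Vect(\calN/\hH)$ be the category of $\hH$-equivariant vector bundles on $\calN$. For a representation $V$ of $\hH$, let $\chi$ be the endomorphism of $V\otimes\calO_\calN$ given on the fiber at $\xi$ by the action of $\xi$. If $V$ is a representation of ${}^LG_E$, then $W_E$ acts diagonally on $V\otimes\calO_\calN$, and $\ga\chi\ga^{-1}=|\ga|\chi$. Hence
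\begin{equation}\label{action}
\ga\longmapsto\ga\circ\exp\big(t_\ell(\ga)\chi\big)
\end{equation}
is again an action of $W_E$.\medskip

\noindent\textbf{Main Theorem.} {\it There is a Frobenius equivariant functor $\calZ_\calG\colon\Vect(\calN/\hH)\to\on{Perv}(\Fl_{\calG,\bar k})$, monoidal and fully faithful when $\calG$ is an Iwahori, such that the following hold for every $\{\mu\}$.\smallskip\\
i\textup{)} There is a $W_E$-equivariant isomorphism
\[
\Psi_{M_{\{\mu\}}}(\IC_{\{\mu\}})\;\simeq\;\calZ_\calG\big(V_{\{\mu\}}\otimes\calO_\calN\big),
\]
where $W_E$ acts on the right by \eqref{action}.\smallskip\\
ii\textup{)} The monodromy filtration of this perverse sheaf is its weight filtration.\smallskip\\
iii\textup{)} For every $x\in M_{\{\mu\}}(k_E)$ and every $i$, there is a decomposition of $W_E$-representations
\[
\calH^i\big(\Psi_{M_{\{\mu\}}}(\IC_{\{\mu\}})\big)_{\bar x}(-d_\mu/2)\;=\;\bigoplus_{j\in\bbZ_{\ge0}}L_{i,j}(-j),
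\]
where each $L_{i,j}$ has finite image, and its character is $\bbZ$-valued and independent of $\ell$. An element of $I_E$ which acts trivially on $V_{\{\mu\}}$ acts trivially on every $L_{i,j}$.}\medskip

The functor $\calZ_\calG$ comes from Gaitsgory's central functor \cite{Ga01} for a group $H$ over $k(\!(t)\!)$ with dual group $\hH$, which splits over an unramified extension. The local models of $G$ enter its definition only through one normalizing scalar for each simple factor of $\hH$. If $U_\nu$ runs through the irreducible representations of $\hH$, then i) reads
\[
\Psi_{M_{\{\mu\}}}(\IC_{\{\mu\}})\simeq\bigoplus_\nu\Hom_{\hH}(U_\nu,V_{\{\mu\}})\otimes\calZ_\calG(U_\nu\otimes\calO_\calN),
\]
with $\ga\in I_E$ acting by $\ga\otimes\exp(t_\ell(\ga)\chi)$. On semi-simple traces, i) says that the test function of $(G,V_{\{\mu\}})$ is that of $(H,V_{\{\mu\}}^{I_E})$. This accounts for the inertia invariants in \cite{HR21}.\medskip

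\noindent\textbf{Example.} Let $G$ be an adjoint unitary group in four variables for a ramified quadratic extension with quadratic character $\eta$, and let $\mu=(1,1,0,0)$. Then $\hH=\on{Sp}_4$ and $V_{\{\mu\}}=U\oplus\eta$ with $\dim U=5$. So at every parahoric level, also for $p=2$, the nearby cycles are the sum of $\calZ_\calG(U\otimes\calO_\calN)$ and a skyscraper sheaf with stalk $\eta$. Inertia acts trivially on the cohomology sheaves of the first summand.\medskip

We do not treat deeper levels or integral coefficients. Nor do we give closed formulas for the Betti numbers of the stalks of Gaitsgory's sheaves, to which the theorem reduces all other cases.

\subsection{Relation to earlier work}
If $G$ is quasi-split and $\calG$ is very special, the monodromy operator vanishes, and the nearby cycles are described by the ramified Satake equivalence \cite{Zhu15,Ri16,PZ13,vdH}. At Iwahori level, their image in the anti-spherical quotient is described by the equivalence of Arkhipov and Bezrukavnikov \cite{AB09}, which is our main tool. It was extended to tamely ramified groups in equal characteristic by \c{C}ilo\u{g}lu \cite{Cil}, and to split $p$-adic groups without factors of type $E_8$, $F_4$, $G_2$ by Ansch\"utz, Louren\c co, Wu and Yu \cite{ALWY}. The latter paper asks for a comparison of the various central functors.

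Part ii) is Gabber's theorem in equal characteristic \cite{BB93}. For minuscule $\{\mu\}$ it follows from work of Hansen and Zavyalov \cite{HZ}. We use both results; the remaining case is left open in \cite{ALWY}. Concerning iii), for split groups in equal characteristic the weights were bounded by G\"ortz and Haines \cite{GH06}, and a motivic central functor was constructed in \cite{CHS}.

\subsection{Strategy of proof}
For wildly ramified $G$ we know of no geometric relation between the local models of $G$ and $H$. We compare the categories of sheaves on the special fibers instead, and recognize the nearby cycles by their formal properties. There are three steps.\smallskip\\
{\it a\textup{)} Comparison of the Hecke categories of $G$ and $H$.}\smallskip\\
{\it b\textup{)} Identification of the relevant perverse sheaves with vector bundles on $\calN/\hH$.}\smallskip\\
{\it c\textup{)} Tannakian determination of the Galois action.}\smallskip\\
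Let $\sfD_G$ be the Iwahori equivariant derived category of the affine flag variety of $G$ over $\bar k$.\medskip

\noindent\textbf{Theorem A.} {\it There is a Frobenius equivariant monoidal equivalence $\sfD_G\simeq\sfD_H$ which preserves intersection complexes, stalks and global cohomology.}\medskip

Equivalences between Hecke categories in mixed and equal characteristic were constructed by Bando \cite{Ban}, Yun and Zhu \cite{YZ}, and Bartling and \c{C}ilo\u{g}lu \cite{BC}, the last two for quasi-split tamely ramified groups. To reach all groups, and to vary $\ell$, we use Soergel's method of bimodules, in the form given to it by Abe \cite{Abe}, together with the graded sheaves of Ho and Li \cite{HL}. Steps b) and c) then give the following result, which implies part i) of the Main Theorem.\medskip

\noindent\textbf{Theorem B.} {\it Let $\calI$ be an Iwahori group scheme. The nearby cycles functor $\Rep(\hG)\to\sfD_G$ is isomorphic, as a $W_F$-equivariant monoidal functor, to $V\mapsto\calZ_\calI(V\otimes\calO_\calN)$ with the equivariant structure \eqref{action}.}

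\subsection{Other results}
Bezrukavnikov's equivalence \cite[Thm 1]{Bez16} for $H$ takes the central sheaf of $U\in\Rep(\hH)$ to the structure sheaf of the diagonal tensored with $U$. Composing it with Theorems A and B gives the following, where $\tN\to\calN$ is the Springer resolution.\medskip

\noindent\textbf{Corollary.} {\it There is a monoidal equivalence $\sfD_G\simeq D^b\on{Coh}^{\hH}(\tN\times^L_{\hh}\tN)$ under which convolution with the nearby cycles attached to $V\in\Rep(\hG)$ becomes the tensor product with $V$.}

\subsection{Overview}
In \S\ref{recall} we list the known properties of nearby cycles that we use. Steps a), b) and c) occupy \S\ref{hecke}, \S\ref{cone} and \S\ref{galois}. The Main Theorem is proved in \S\ref{final}.

\subsection{Notation}
We write $A\langle n\rangle=A[n](n/2)$. We fix a finite Galois extension $F'/F$ which contains $E$, splits $G$, and has a residue field $k'=\mathbb F_{q'}$ whose Frobenius acts trivially on the Iwahori--Weyl group of $G_{\breve F}$. We let $\phi\in W_{F'}$ be a geometric Frobenius. A \emph{Weil structure} on a complex $A$ over $\bar k$ is an isomorphism $\phi^*A\simeq A$.

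\section{Recollections on nearby cycles}\label{recall}

In this section $G$ need not be adjoint.

\subsection{The Hecke category}
Choose an Iwahori group scheme $\calI\to\calG$. Let $S$ be a maximal $\breve F$-split $F$-torus whose apartment contains the alcove of $\calI$, and let $T$ be its centralizer. Let $\bW$ be the Iwahori--Weyl group over $\breve F$, with length function $l$ and subgroup $\Omega$ of length zero elements. Its translation subgroup is $X=X_*(T)_{I_F}=X^*(\hT^{I_F})$, and we put $W_0=\bW/X$. For dominant $\la\in X$ the translation $t^\la$ has length $\langle2\rho,\la\rangle$.

Let $\Fl$ be the affine flag variety of $\calI$ over $\bar k$, formed with Witt vectors if $F$ is $p$-adic. Let $\sfD_G$ be the stable $\infty$-category of $L^+\calI$-equivariant constructible $\La$-complexes on $\Fl$ with bounded support. It is monoidal under convolution $\star$, and $W_F$ acts on it through $W_F/I_F$. For $w\in\bW$ we have the standard, costandard and simple perverse sheaves $\Delta_w$, $\nabla_w$, $\IC_w$, with $\IC_w$ normalized to have weight zero. The Grothendieck ring of $\sfD_G$ is $\bbZ[\bW]$, with $[\Delta_w]=[\nabla_w]=w$. If $\pi\colon\Fl\to\Fl_{\calG,\bar k}$ is the projection and $w_\calG$ is the longest element of the Weyl group of $\calG$, then
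\begin{equation}\label{pushpull}
\pi^*\pi_*A\langle l(w_\calG)\rangle=A\star\IC_{w_\calG}.
\end{equation}

\begin{dfn}
Let $\sfC_G\subset\sfD_G$ be the full monoidal subcategory of perverse sheaves $A$ such that $A\star-$ and $-\star A$ are $t$-exact and $[A]\in\bbZ[X]^{W_0}$.
\end{dfn}

Let $\bbH(A)$ be the $L^+\calI$-equivariant cohomology of $A$. It is a graded bimodule over $R=H^*(BL^+\calI)$, the ring of polynomial functions on $X\otimes\La$ with linear forms in degree $2$. There is a cup product $\bbH(A)\otimes_R\bbH(B)\to\bbH(A\star B)$. We put
\[
\om(A)=\bigoplus_iH^i(\Fl,A)(i/2),
\]
and we denote the forgetful map of vector spaces $\bbH(A)\to\om(A)$ by $a\mapsto\bar a$.

\subsection{Nearby cycles}
For $V\in\Rep(\hG)$, let $\Psi_\calG(V)$ be the nearby cycles of the corresponding Satake sheaf on the geometric generic fiber of the Beilinson--Drinfeld Grassmannian of $\calG$. Write $\Psi=\Psi_\calI$. These functors are $W_F$-equivariant. In particular $W_{F'}$ acts on every $\Psi_\calG(V)$, and $W_E$ acts on $\Psi_\calG(V_{\{\mu\}})=\Psi_{M_{\{\mu\}}}(\IC_{\{\mu\}})$.

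By Grothendieck's monodromy theorem, an open subgroup of $I_{F'}$ acts on $\Psi_\calG(V)$ by $\exp(t_\ell(\ga)N_V)$ with $N_V$ nilpotent. We have $\ga N\ga^{-1}=|\ga|N$, and
\begin{equation}\label{WD}
r(\ga)=\ga\circ\exp\big(-t_\ell(\ga)N\big)
\end{equation}
is a second equivariant structure, for which $I_{F'}$ acts on each object through a finite quotient. We use the following facts.\smallskip

\noindent(N1) The functor $\Psi$ is monoidal, $\Psi_\calG=\pi_*\Psi$, and $\om(\Psi(V))=V$ with the grading given by $2\rho$. All of this is $W_F$-equivariant.\smallskip

\noindent(N2) The complex $\Psi(V)$ lies in $\sfC_G$, and its class is the character of $V|_{\hT^{I_F}}$.\smallskip

\noindent(N3) If $G$ is residually split and $M\supset T$ is an $F$-Levi subgroup, then the constant term functor takes $\Psi(V)$ to the nearby cycles for $M$ attached to $V|_{\widehat M}$, compatibly with inertia.\smallskip

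\noindent(N4) If $F$ has equal characteristic, or if $V$ is minuscule, then the $i$-th graded piece of the monodromy filtration of $\Psi_\calG(V)$ is pure of weight $i$.\smallskip

In equal characteristic, (N1) follows from the K\"unneth formula and smooth and proper base change as in \cite{Ga01}, together with \cite[Thm 3.10]{HR21}. The exactness in (N2) is \cite[Thm 6.14]{HR21}. The class is given by \cite[Cor 6.9]{HR21}, because a stalk and the corresponding hyperbolic stalk have the same Euler characteristic. Fact (N3) is \cite[Thm 6.5]{HR21}, and (N4) is Gabber's theorem \cite[\S5.1]{BB93}.

In mixed characteristic, (N1)--(N3) are in \cite[\S6, \S8]{AGLR} and \cite[Thm 1.1, \S4]{ALWY}. The latter works with residually split groups, which suffices since (N2) can be checked after an unramified extension. Fact (N4) follows from the representability of minuscule local models \cite[Thm 1.2]{AGLR} and \cite[Thm 4.4.4]{HZ}.

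By (N1), $N$ is a tensor derivation of $\Psi$ with $\om(N)=0$. Hence (N1) also holds for the equivariant structure $r$. The next lemma is a variant of \cite[Prop 5.2.6]{Zhu17}.

\begin{lem}\label{kunneth}
Let $\bbH_\eta(V)\subset\bbH(\Psi(V))$ be the image under specialization of the $L^+G$-equivariant cohomology of the Satake sheaf. Then $\bbH_\eta(V)\to\om(\Psi(V))=V$ is surjective. For $a\in\bbH_\eta(V)$ and $b\in\bbH_\eta(V')$, we have $\overline{a\cup b}=\bar a\otimes\bar b$ in $V\otimes V'$.
\end{lem}
\begin{proof}
Specialization commutes with cup products and with forgetting equivariance, so we may work on the geometric generic fiber. Surjectivity holds because $H^*(BG)$ is even and the cohomology of a simple Satake sheaf lives in one parity.

The monoidal structure of the fiber functor is defined by fusion, cf.\ \cite[\S5.2]{Zhu17}, \cite[VI.9]{FS}. That is, the cohomology of the convolution Grassmannian with two moving legs is a local system, and it is identified with $V\otimes V'$ away from the diagonal. This Grassmannian maps to the Hecke stacks at the two legs. Pulling back $a$ and $b$ gives a local section of the local system. Its value on the diagonal is $\overline{a\cup b}$. Away from the diagonal the Grassmannian is a product, and the value is $\bar a\otimes\bar b$.
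\end{proof}

\section{Comparison of Hecke categories}\label{hecke}

\subsection{Dependence on the Iwahori--Weyl group}
Let $G_1,G_2$ be semi-simple groups over two local fields with the same residue field $k$, and assume that their translation groups are torsion free. We use coefficient fields $\La_1,\La_2$, possibly for different primes $\ell$. Suppose given a Frobenius equivariant isomorphism $\bW_1\simeq\bW_2$ preserving lengths and translations, and an abstract field isomorphism $\La_1\simeq\La_2$ matching the chosen square roots of $q$.

\begin{prop}\label{transport}
These data induce an exact monoidal Frobenius equivariant equivalence $\Theta\colon\sfD_{G_1}\to\sfD_{G_2}$ with the following properties.\smallskip\\
i\textup{)} It commutes with $\bbH$, with the cup product, and with $\bbH\to\om$, compatibly with Frobenius.\smallskip\\
ii\textup{)} It takes $\IC_w$, with its Weil structure, to $\IC_w$. In particular it is $t$-exact, preserves weights, and takes $\sfC_{G_1}$ onto $\sfC_{G_2}$.\smallskip\\
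iii\textup{)} For corresponding parahorics it commutes with $A\mapsto\calH^i(\pi_*A)_w$, compatibly with all powers of Frobenius fixing $w$.
\end{prop}
\begin{proof}
Let $G$ be one of the two groups. We reconstruct $\sfD_G$ from $\bW$, $\La$ and $q$. These determine $R$ and its Frobenius action: on linear forms, the latter is $q$ times the action induced from $X$.\smallskip

\emph{Step (1): Purity.} A \emph{Bott--Samelson complex} is a product $\calE=\IC_\tau\star\IC_{s_1}\star\dots\star\IC_{s_n}$, with $\tau\in\Omega$ and simple reflections $s_i$. Let $s$ be simple and write $\{w,ws\}=\{w'<w''\}$. The stalk of $\calE\star\IC_s$ at $w$ is computed on a projective line made of two cells, so it is an extension of $\calE_{w'}\langle1\rangle$ by $\calE_{w''}\langle-1\rangle$. By induction, the stalks of $\calE$ in degree $i$ vanish unless $i\equiv n\bmod 2$, and they are pure of weight $i$. By duality the same holds for costalks.

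Now filter by Schubert cells. We find that $\Ext^i(\calE,\calE')$, $\bbH^i(\calE)$ and $H^i(\Fl,\calE)$ are pure of weight $i$. We also find that $\bbH(\calE)$ has a filtration whose graded pieces are shifts of the equivariant costalks, and that these are free left $R$-modules.\smallskip

\emph{Step (2): Semi-simple complexes.} Let $\sfB$ be the full subcategory of the homotopy category of $\sfD_G$ formed by the direct sums of shifts of the $\IC_w$. By the decomposition theorem, it is generated by the Bott--Samelson complexes under shifts, sums and summands.

Let $Q=\on{Frac}(R)$. Following \cite{Abe}, let $\sfA$ be the category of graded $R$-bimodules $M$, finite free on the left, with a decomposition $Q\otimes_RM=\bigoplus_{w\in\bW}M_w$ such that $mf=w(f)m$ for $m\in M_w$ and $f\in R$. Morphisms have degree zero and respect the decompositions. This category is monoidal under $\otimes_R$.

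The fixed points on $\Fl$ of the maximal torus of $L^+\calI$ are indexed by $\bW$. So the localization theorem lifts $\bbH$ to a functor $\sfB\to\sfA$, which is Frobenius equivariant by transport of structure. By freeness and the Leray--Hirsch theorem, the cup product makes it monoidal.

We claim that it is fully faithful. Every object of $\sfB$ is dualizable, because $\IC_\tau$ is invertible and $\IC_s$ is self-dual. So it suffices to consider morphisms from the unit object. Put $M=\bbH(\calE)$. In $\sfA$, the morphisms from the unit to shifts of $M$ form the module $M\cap M_e$. In $\sfB$, they form the equivariant costalk of $\calE$ at $e$. By Step (1) this costalk is a submodule of $M$ with free quotient, and by localization it spans $M_e$. So it equals $M\cap M_e$, which proves the claim.

The image of $\IC_\tau$ is $R$ twisted by $\tau$. The image of $\IC_s$ is $R\otimes_{R^s}R$ shifted by one, with its components at $e$ and $s$. Hence $\sfB$, with its monoidal structure, Frobenius action and functor $\bbH$, depends only on our data. So does $\om|_\sfB=\La\otimes_R\bbH$.\smallskip

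\emph{Step (3): All complexes.} Let $\sfV$ be the category of perfect complexes of graded $\La$-vector spaces. Let $\sfD^{\rm gr}$ be the base change of the mixed version of $\sfD_G$ over $k'$ along the symmetric monoidal functor $D^b_{\rm m}(\on{Spec}k')\to\sfV$ which turns weights into a grading \cite[\S2]{HL}. It is a $\sfV$-linear monoidal category with an action of Frobenius. By {\it loc.\,cit.}, applied to finite type truncations of the Hecke stack, the morphism complex in $\sfD^{\rm gr}$ between two mixed complexes is the weight zero part of their geometric morphism complex.

This has two consequences. First, the functor
\begin{equation}\label{degrade}
\sfD^{\rm gr}\otimes_{\sfV}D^b(\La)\longrightarrow\sfD_G
\end{equation}
is fully faithful. It is an equivalence because its image contains all $\IC_w$. Second, by Step (1), the morphism complexes in $\sfD^{\rm gr}$ between the objects $\IC_w\langle n\rangle$ are concentrated in degree zero. So their direct sums form a full monoidal subcategory which is an ordinary category, equivalent to $\sfB$. It generates $\sfD^{\rm gr}$, and therefore $\sfD^{\rm gr}=K^b(\sfB)$ is its stable envelope. In the same way, $\sfV$ is the stable envelope of the category of direct sums of the $\La\langle n\rangle$.

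Taking stable envelopes is a symmetric monoidal operation. So the monoidal structure, the $\sfV$-action and the Frobenius action on $\sfD^{\rm gr}$ are induced from $\sfB$. By Step (1), equivariant and ordinary cohomology take $\sfB$ to direct sums of the $\La\langle n\rangle$. Hence these functors, the map between them and the cup product are induced from $\sfB$ as well. Step (2) and \eqref{degrade} now give $\Theta$ and part i).\smallskip

\emph{Step (4): Proof of ii\textup{)} and iii\textup{)}.} In the Bott--Samelson complex of a reduced expression of $w$, the sheaf $\IC_w$ is the unique indecomposable summand whose image in $\sfA$ has a non-zero component at $w$. So $\Theta(\IC_w)\simeq\IC_w$. The Weil structure of $\IC_w$ is the only one acting trivially on the lowest graded piece of $\om(\IC_w)$, so it is preserved by i). This proves ii).

For iii) we may assume by \eqref{pushpull} that the parahoric is $\calI$. Let $j_w$ be the inclusion of the orbit of $w$. By ii), $\Theta$ preserves the subcategories of complexes supported on closed unions of orbits. So it commutes with $j_{w!}j_w^*$, and it preserves $\Delta_w=j_{w!}j_w^*\IC_w$. Up to a fixed Tate twist we have
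\[
\calH^{n-l(w)}(A)_w=\Hom\big(\Delta_w,{}^pH^n(j_{w!}j_w^*A)\big),
\]
and iii) follows.
\end{proof}

\subsection{The group $H$}
We return to our adjoint group $G$.

\begin{lem}\label{groupH}
There is a semi-simple group $H$ over $k(\!(t)\!)$, split by an unramified extension, whose dual group is $\hH$ with its action of $\Phi$, and whose Iwahori--Weyl group is $\bW$ with its length function and Frobenius action.
\end{lem}
\begin{proof}
Assume first that $G$ is quasi-split. A very special vertex of the alcove gives a Frobenius stable decomposition $\bW=X\rtimes W_0$. The character lattice of $\hH$ is $X$, and its roots are the coroots of the \'echelonnage root system of $G_{\breve F}$, cf.\ \cite{Hai18}. So $\bW$ is the extended affine Weyl group of the group dual to $\hH$. The pinning of $\hG$ induces a $\Phi$-stable pinning of $\hH$. We take for $H$ the corresponding unramified group.

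In general, let $G^*$ be the quasi-split inner form and $H^*$ the group just attached to it. By Kottwitz's theorem, the map $\Omega=\pi_1(G)_{I_F}\to H^1(F,G^*)$ is surjective. So $G$ is obtained from $G^*$ by composing Frobenius with conjugation by a lift of some $\tau\in\Omega$. We twist $H^*$ by the same element $\tau$.
\end{proof}

Proposition \ref{transport} now gives an equivalence $\Theta\colon\sfD_G\to\sfD_H$, which proves Theorem A. The cocharacter $2\rho$ of $\hT^{I_F}$ is the same for $G$ and $H$, since in both cases it gives the lengths of dominant translations.

\section{Central sheaves and the nilpotent cone}\label{cone}

\subsection{The Arkhipov--Bezrukavnikov equivalence}
Let $Z\colon\Rep(\hH)\to\sfC_H$ be the nearby cycles functor of $H$. Over $\bar k$ it is Gaitsgory's functor, and $Z(U)\star A\simeq A\star Z(U)$ for all perverse $A$. We choose the dominant chamber so that $t^\la$ is minimal in $W_0t^\la$ for dominant $\la$. Write $\tN=\hH\times^{\hB}\mathfrak n$, and index its line bundles so that $\calO(\la)$ is semi-ample for dominant $\la$. We use the following results of \cite{AB09}, cf.\ also \cite{AR}.\smallskip

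\noindent(AB1) The $\nabla_w$ satisfy the braid relations and have inverses $\Delta_{w^{-1}}$. The socle of $\nabla_w$ is $\IC_w$, and its head is $\IC_\tau$ for some $\tau\in\Omega$.\smallskip

\noindent(AB2) There are perverse sheaves $J_w$ with $[J_w]=w$ such that every convolution exact perverse sheaf is an iterated extension of them. For $\la,\la'\in X$ we have $J_\la\star J_{\la'}\simeq J_{\la+\la'}$, and $J_\la=\nabla_{t^\la}$ for dominant $\la$.\smallskip

\noindent(AB3) There is a $t$-exact functor of right $\sfD_H$-modules $\Av\colon\sfD_H\to\sfD_{\rm IW}$. On hearts it is the Serre quotient by the $\IC_w$ with $w$ not minimal in $W_0w$.\smallskip

\noindent(AB4) There is a monoidal triangulated functor $\calF\colon D^b\on{Coh}^{\hH}(\tN)\to\sfD_H$ extending $Z$, with $\calF(\calO(\la))=J_\la$ and $\calF(\chi)=N$. The composition $\Av\circ\calF$ is an equivalence.\smallskip

By (AB2), every object of $\sfC_H$ is an iterated extension of sheaves $J_\la$ with $\la\in X$.

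\begin{lem}\label{ff}
The functor $\Av$ is fully faithful on $\sfC_H$.
\end{lem}
\begin{proof}
Right convolution with $J_\la$ is an equivalence which commutes with $\Av$. So it suffices to treat iterated extensions of sheaves $\nabla_{t^\la}$ with $\la$ dominant. By (AB1) and (AB3), these have no non-zero subobject or quotient killed by $\Av$. Morphisms between such objects do not change in the Serre quotient.
\end{proof}

\subsection{Vector bundles on the nilpotent cone}
Every object of $\Vect(\calN/\hH)$ is isomorphic to $U\otimes\calO_\calN$, where $U$ is its fiber at $0$. Indeed, $U$ lifts equivariantly to global sections, and $0$ lies in the closure of every orbit. Since $\calO(\tN)=\calO(\calN)$, pullback makes $\Vect(\calN/\hH)$ a full subcategory of $\on{Coh}^{\hH}(\tN)$.

\begin{prop}\label{rigid}
The functor $\calF$ restricts to a monoidal equivalence $\Vect(\calN/\hH)\simeq\sfC_H$.
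\end{prop}
\begin{proof}
Full faithfulness follows from (AB4) and Lemma \ref{ff}. Let $A\in\sfC_H$. We have to show that $A\simeq Z(U)$ for some $U$. The category $\sfD_H$ is the part of $\sfD_{H_{\rm ad}}$ supported on certain connected components, compatibly with $Z$, and the other components are translates by elements of length zero. So we may assume that $\hH$ is simply connected.

Let $\calV$ correspond to $\Av(A)$ under (AB4). It is an iterated extension of line bundles, hence a vector bundle on $\tN$. By Lemma \ref{ff}, it suffices to show that $\calV\simeq U\otimes\calO_{\tN}$.\smallskip

\emph{Step (1): A vanishing statement.} Let $\alpha$ be a simple root of $\hH$, with reflection $s$. The complex $\Av(A)\star\IC_s$ is perverse. Since $[A]$ is central, it has the same class as $\Av(\IC_s)\star A=0$, and so it vanishes. As $-\star\IC_s$ is self-adjoint, we get
\begin{equation}\label{orth}
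R\Hom(\Av(A),B\star\IC_s)=0\qquad\text{for all }B\in\sfD_{\rm IW}.
\end{equation}
For $\la\in X$, let $C_\la$ correspond to $\Av(J_\la)\star\IC_s$. For $U\in\Rep(\hH)$, the complex $C_\la\otimes U$ corresponds to $\Av(J_\la\star Z(U))\star\IC_s$. Applying \eqref{orth} for all $U$ gives
\begin{equation}\label{vanish}
R\Gamma(\tN,\calV^\vee\otimes C_\la)=0.
\end{equation}

\emph{Step (2): Restriction to the zero section.} Take $\la$ with $\langle\la,\alpha^\vee\rangle=1$. Bernstein's relation in the affine braid group gives $J_{\la-\alpha}\simeq\Delta_s\star J_\la\star\Delta_s$. The exact sequence $0\to\IC_e\to\Delta_s\to\IC_s\to0$ shows first that $\Av(J_{\la-\alpha})\simeq\Av(J_\la)\star\Delta_s$, and then that $C_\la$ is the cone of a map $\calO(\la)\to\calO(\la-\alpha)$. This map is non-zero, by \eqref{vanish} for $A=\IC_e$ and because $\calO(\la)$ has non-zero sections. Since $\tN$ has a dense orbit, such a map is unique up to a scalar. It is therefore the equation of the divisor $D_\alpha=\hH\times^{\hB}\mathfrak n_\alpha$, where $\mathfrak n_\alpha$ is the nilradical of the Lie algebra of the minimal parabolic $\widehat P_\alpha$. Thus $C_\la=\calO_{D_\alpha}(\la-\alpha)$.

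Consider the $\mathbb P^1$-bundle $f\colon D_\alpha\to T^*(\hH/\widehat P_\alpha)$. We may add to $\la$ any character of $\widehat P_\alpha$. So by \eqref{vanish}, the complex $Rf_*(\calV^\vee\otimes C_\la)$ has no cohomology after twisting by any power of an ample line bundle, and hence it is zero. As $C_\la$ has degree $-1$ on the fibers of $f$, the bundle $\calV$ is trivial on every fiber.

Let $P=\Gamma(\mathfrak n,\calV)$, let $\mathfrak m\subset\calO(\mathfrak n)$ be the ideal of $0$, and put $U=P/\mathfrak mP$. We have shown that the $\hB$-module $U$ extends to every $\widehat P_\alpha$. By \cite{CPS78}, it then extends to $\hH$.\smallskip

\emph{Step (3): Extension from the zero section.} The group $\Ext^1_{\hB}(U,\mathfrak m^nP/\mathfrak m^{n+1}P)$ is a summand of $(\on{End}(U)\otimes H^1(\tN,\calO))^{\hH}$, which is zero by \cite{Hes76}. The group $\Ext^1_{\hB}(U,\mathfrak m^nP)$ is a subquotient of the space of torus equivariant maps $\mathfrak n\otimes U\to\mathfrak m^nP$, which is zero for large $n$. Hence $\Ext^1_{\hB}(U,\mathfrak mP)=0$, and $P\to U$ has a $\hB$-equivariant section. This gives a map $U\otimes\calO_{\tN}\to\calV$ which is an isomorphism along the zero section. It is an isomorphism, because every non-empty closed $\hH$-stable subset of $\tN$ meets the zero section.
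\end{proof}

\begin{lem}\label{fiber}
i\textup{)} The equivalence of Proposition \ref{rigid} is Frobenius equivariant.\smallskip\\
ii\textup{)} For $A,B\in\sfC_H$, the rule $\bar a\otimes\bar b\mapsto\overline{a\cup b}$ defines an isomorphism $\om(A)\otimes\om(B)\simeq\om(A\star B)$.\smallskip\\
iii\textup{)} With this structure, $\om\circ\calF$ is isomorphic, as a Frobenius equivariant monoidal functor, to the fiber at $0\in\calN$, graded by $2\rho$.
\end{lem}
\begin{proof}
We first note that the morphisms between the bundles $U\otimes\calO_\calN$ are generated, under sums, composition and tensor products, by constant morphisms and by $\chi$. Indeed, if $U_0$ is faithful, then $\hh$ is a summand of $U_0\otimes U_0^\vee$, so the tautological section of $\hh\otimes\calO_\calN$ is obtained from $\chi\otimes1$ and constant morphisms. A morphism which is homogeneous of degree $n$ is a constant morphism composed with the $n$-th tensor power of this section.

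The functor $Z$ is Frobenius equivariant and monoidal, and Frobenius multiplies both $N$ and $\chi$ by $q^{-1}$. So the equivariant structure of $Z$ is natural for all morphisms of vector bundles. This proves i).

For ii), let $A=Z(U)$. By Lemma \ref{kunneth} the map $\bbH(A)\to\om(A)$ is surjective, so its kernel is $R^{>0}\bbH(A)$. This kernel contains $\bbH(A)R^{>0}$. Indeed, right multiplication by a character of $L^+\calI$ is the cup product with the Chern class of the associated line bundle on $\Fl$. That line bundle extends to the Beilinson--Drinfeld Grassmannian, using the fiber of the universal torsor at $t=0$, and the extension is trivial on the generic fiber. It follows that $\overline{a\cup b}$ depends only on $\bar a$ and $\bar b$. By Lemma \ref{kunneth}, the resulting map is the identity of $U\otimes U'$ when $B=Z(U')$.

This proves ii), and it proves iii) on constant morphisms. Since $\om(N)=0$ and $\chi$ vanishes at $0$, part iii) follows from the first paragraph.
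\end{proof}

\section{The Galois action}\label{galois}

By Propositions \ref{transport} and \ref{rigid}, we have a Frobenius equivariant monoidal equivalence
\[
\calZ^\circ=\Theta^{-1}\circ\calF\colon\Vect(\calN/\hH)\overset{\simeq}{\longrightarrow}\sfC_G,
\]
and Lemma \ref{fiber} holds for $\sfC_G$ and $\calZ^\circ$. As $I_F$ acts trivially on both categories, $\calZ^\circ$ is $W_F$-equivariant.

\subsection{The Weil group action}

\begin{lem}\label{split}
Let $\calV\in\Vect(\calN/\hH)$ carry an $\hH$-equivariant automorphism $\phi$ which covers the dilation by $q'$ and is trivial on the fiber $\calV_0$. Then the maps $\Gamma(\calV)^\phi\to\calV_0$ and $\Gamma(\calV)^\phi\otimes\calO_\calN\to\calV$ are isomorphisms.
\end{lem}
\begin{proof}
The $\hH$-isotypic components of $\Gamma(\calV)$ are finite dimensional, so the filtration by order of vanishing at $0$ is finite on each of them. On its $n$-th graded piece $\phi$ acts by $q'^{-n}$. This gives the first assertion. The second follows because $0$ lies in every orbit closure.
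\end{proof}

\begin{prop}\label{recognize}
Let $\Psi'\colon\Rep(\hG)\to\sfC_G$ be a $\La$-linear $W_F$-equivariant monoidal functor. Assume the following.\smallskip\\
a\textup{)} The group $I_{F'}$ acts on each $\Psi'(V)$ through a finite quotient.\smallskip\\
b\textup{)} As a $W_F$-equivariant monoidal functor, $\om\circ\Psi'$ is isomorphic to the forgetful functor, graded by $2\rho$.\smallskip\\
c\textup{)} The class of $\Psi'(V)$ is the character of $V|_{\hT^{I_F}}$.\smallskip\\
Then $\Psi'$ is isomorphic, as a $W_F$-equivariant monoidal functor, to $V\mapsto\calZ^\circ(V\otimes\calO_\calN)$ with the diagonal action.
\end{prop}
\begin{proof}
Write $\Psi'(V)=\calZ^\circ(\calV(V))$, and let $V^\flat\in\Rep(\hH)$ be the fiber of $\calV(V)$ at $0$. By b) and Lemma \ref{fiber} iii), the group $W_{F'}$ acts trivially on $V^\flat$. An automorphism of $\calV(V)$ which is trivial at $0$ is unipotent, so by a) the group $I_{F'}$ acts trivially on $\calV(V)$. By Lemma \ref{split}, the $W_{F'}$-invariant sections give an isomorphism
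\[
V^\flat\otimes\calO_\calN\simeq\calV(V).
\]
It is natural and monoidal in $V$, and it is $W_F$-equivariant because $W_{F'}$ is normal in $W_F$.

Again by b) and Lemma \ref{fiber} iii), the functor $V\mapsto V^\flat$ commutes with the forgetful functors, monoidally and equivariantly. By Tannaka duality, it is the pullback along a $W_F$-equivariant homomorphism $\iota\colon\hH\to\hG$. Since $I_F$ acts trivially on $\hH$, the image of $\iota$ lies in $\hG^{I_F}=\hH$. Comparing gradings gives $\iota\circ2\rho=2\rho$, and hence $\iota(\hT^{I_F})\subset\hT$.

By (N2) for $H$, the class of $\Psi'(V)$ is the character of $V^\flat$. So by c), every $V$ has the same character on $\hT^{I_F}$ through $\iota$ as through the inclusion. The two maps $\hT^{I_F}\to\hT$ therefore differ by an element of the Weyl group of $\hG$. This element fixes $2\rho$, so it is trivial.

Thus $\iota$ is an endomorphism of $\hH$ which is the identity on a maximal torus. It is therefore conjugation by an element of $\hT^{I_F}/Z(\hH)$, and this element is fixed by $\Phi$. The $\Phi$-fixed subgroup of $\hT^{I_F}/Z(\hH)$ is connected, because $\Phi$ permutes the simple roots. So our element lifts to a $W_F$-fixed element of $\hT$. Multiplication by this lift is a monoidal equivariant isomorphism $V|_{\hH}\simeq V^\flat$.
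\end{proof}

\subsection{The monodromy operator}
By (N1), (N2) and Lemma \ref{kunneth}, the proposition applies to $\Psi$ with the equivariant structure $r$. Fix an isomorphism
\begin{equation}\label{iso}
(\Psi(V),r)\simeq\calZ^\circ(V\otimes\calO_\calN)
\end{equation}
as in the proposition. Since $\calZ^\circ$ is fully faithful, $N$ becomes a tensor derivation of $V\mapsto V\otimes\calO_\calN$. Such a derivation is an $\hH$-equivariant morphism $c\colon\calN\to\hg$.

\begin{prop}\label{monodromy}
The map $c$ is the restriction of an automorphism of $\hh$ which commutes with $\Phi$ and is a scalar on each simple factor.
\end{prop}
\begin{proof}
The relation $r(\ga)Nr(\ga)^{-1}=|\ga|N$ reads
\[
\ga\big(c(|\ga|\,\ga^{-1}(\xi))\big)=|\ga|\,c(\xi).
\]
Taking $\ga\in I_F$ shows that $c$ has values in $\hg^{I_F}=\hh$. Taking $\ga=\phi$ shows that $c$ is homogeneous of degree one, hence linear. Taking $\ga=\Phi$ then shows that $c$ commutes with $\Phi$. By Schur's lemma, $c$ is a scalar on each simple factor of $\hh$.

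It remains to show that these scalars are non-zero. The simple factors of $\hh$ correspond to the $I_F$-orbits of simple factors of $\hG$. If one of the scalars vanishes, then $N_V=0$ for all representations $V$ of some simple factor of $\hG$. If none vanishes, then $N_V\neq0$ for every non-trivial $V$, since $\hh$ contains a regular nilpotent element of $\hg$.

Assume first that all simple factors of $\hG$ have type $A$. Each of them has a non-trivial minuscule representation $V$. If $N_V=0$, then $\Psi(V)$ is pure by (N4), hence semi-simple over $\bar k$ by \cite[5.3.8]{BBD}. But by \eqref{iso} its endomorphism algebra contains the non-zero central nilpotent element $\chi$. This contradiction proves the proposition in type $A$.

In general, suppose that $N_V=0$ for a non-trivial $V$. After an unramified extension, $G$ is residually split. Choose a Levi subgroup $M\supset T$ of relative semi-simple rank one such that the derived group of $\widehat M$ acts non-trivially on $V$. By (N3), the monodromy operator for $M$ vanishes on every irreducible constituent of $V|_{\widehat M}$. Passing to $M_{\rm ad}$ does not change these nearby cycles. So the monodromy operator for $M_{\rm ad}$ vanishes on a non-trivial representation. But the absolute root system of $M$ is a union of systems of type $A_1$ or $A_2$, and this contradicts the first case.
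\end{proof}

\begin{proof}[Proof of Theorem B]
The automorphism $c$ of $\calN$ commutes with $\hH\rtimes W_F$. Define $\calZ_\calI=\calZ^\circ\circ c^*$. The functor $c^*$ fixes $V\otimes\calO_\calN$ with its diagonal action, and it takes $\chi$ to the derivation $c$. So \eqref{iso} is an isomorphism $\Psi(V)\simeq\calZ_\calI(V\otimes\calO_\calN)$ which matches $r$ with the diagonal action and $N$ with $\chi$. By \eqref{WD}, it matches the Galois action with \eqref{action}.
\end{proof}

\section{Application to the test function conjecture}\label{final}

\subsection{Stalks for split groups}
The group $H$ is split over $k'(\!(t)\!)$. We also write $\pi$ for the projection to its partial affine flag variety of type $\calG$.

\begin{lem}\label{stalks}
Let $U\in\Rep(\hH)$ be irreducible of highest weight $\nu$, and put $d_\nu=\langle2\rho,\nu\rangle$. On $\calH^i(\pi_*Z(U))_w(-d_\nu/2)$, the operator $N$ is zero, and $\phi$ is semi-simple with eigenvalues in $\{q'^j\mid j\in\bbZ_{\ge0}\}$.
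\end{lem}
\begin{proof}
The sheaf $Z(U)$ is monodromic for loop rotation, and up to sign $N$ is the logarithm of this monodromy, cf.\ \cite[\S5.2]{AB09}, \cite{AR}. The same then holds for $\pi_*Z(U)$. The point $w$ is fixed by loop rotation, so $N$ is zero on the stalk.

By \cite{GH06}, the Jordan--H\"older constituents of $Z(U)(-d_\nu/2)$ have the form $\IC_v(-l(v)/2-j)$ with $j\in\bbZ_{\ge0}$. The fibers of the maps from Demazure varieties to partial affine flag varieties are paved by affine spaces \cite{dCHL}. These two facts give the assertion on eigenvalues.

The pavings also show that, for a Bott--Samelson complex $\calE$, the operator $\phi$ is the scalar $q'^{n/2}$ on $\calH^n(\pi_*\calE)_w$ and on $\bbH^n(\calE)$. Since $\bbH$ is faithful on $\sfB$, the Weil structures of the $\calE\langle m\rangle$ define a natural isomorphism $\phi^*\simeq\on{id}$ on $\sfB$, and hence on $K^b(\sfB)=\sfD^{\rm gr}$. Stalks and cohomology are computed termwise on $K^b(\sfB)$, so this isomorphism acts on their weight $n$ parts by $q'^{n/2}$.

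The mixed sheaf $Z(U)$ comes from $\sfD^{\rm gr}$. It therefore has a second Weil structure, which is semi-simple on the stalks of $\pi_*Z(U)$ and trivial on $\om(Z(U))$. By Lemmas \ref{fiber} and \ref{split}, any two Weil structures on $Z(U)$ which are trivial on $\om(Z(U))$ are isomorphic. So $\phi$ is semi-simple on the stalks.
\end{proof}

\subsection{Proof of the Main Theorem}
Define $\calZ_\calG=\pi_*\circ\calZ_\calI$. Its values are perverse by \eqref{pushpull} and convolution exactness. Put $V=V_{\{\mu\}}$.\smallskip

\emph{Proof of i\textup{)}.} Apply $\pi_*$ to Theorem B, and use (N1).\smallskip

\emph{Proof of ii\textup{)}.} By \eqref{pushpull}, \eqref{iso} and Proposition \ref{transport} ii), it suffices to prove the assertion for $\pi_*Z(U)$, with $U$ an irreducible constituent of $V|_{\hH}$, and the operator $\calF(c)$. Since $\hG$ is simply connected, $\hH$ is the direct product of its simple factors $\hH_a$. So over $k'$ the sheaf $\pi_*Z(U)$ is an external product of nearby cycles for the corresponding factors of $H$. Moreover
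\begin{equation}\label{sum}
\calF(c)=\sum_ac_aN_a,
\end{equation}
where $N_a$ is the monodromy operator of the $a$-th factor, and $c_a\ne0$ by Proposition \ref{monodromy}. Each factor satisfies (N4). The monodromy filtration of \eqref{sum} is the tensor product of the monodromy filtrations of the factors \cite[1.6.9]{Del80}. This proves ii).\smallskip

\emph{Proof of iii\textup{)}.} The cohomology sheaves are geometrically constant on Iwahori orbits. So we may assume that $x$ is the point attached to an element $w\in\bW$ fixed by the Frobenius of $E$. By \eqref{iso} and Proposition \ref{transport} iii), the stalk at $x$ is a direct sum of stalks of sheaves $\pi_*Z(U_\nu)$, where $U_\nu$ occurs in $V|_{\hH}$. By Lemma \ref{stalks}, applied to each factor of $H$, the operator \eqref{sum} is zero on its cohomology groups. Hence $W_E$ acts on them through $r$. By \eqref{iso}, an element of $I_E$ which is trivial on $V$ then acts trivially.

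For each $\nu$ that occurs, $d_\mu-d_\nu$ is even and non-negative. So by Lemma \ref{stalks}, the normal subgroup $W_{F'}$ acts on $\calH^i(\Psi_\calG(V))_{\bar x}(-d_\mu/2)$ by a direct sum of the characters $|\cdot|^{-j}$ with $j\in\bbZ_{\geq0}$. Its isotypic components give the required decomposition, with $L_{i,j}$ a representation of $\on{Gal}(F'/E)$.

It remains to vary $\ell$. Let $\ell'\neq p$ be a prime, possibly equal to $\ell$, and let $\sigma\colon\La\to\La'=\bar{\mathbb Q}_{\ell'}$ be any field isomorphism. We use the square root $\sigma(q^{1/2})$ in $\La'$. This is harmless, because $\IC_{\{\mu\}}(-d_\mu/2)$ does not depend on the square root. Proposition \ref{transport} with $G_1=G_2=G$ gives a $\sigma$-linear equivalence $\Theta_\sigma$. The pinned group $\hG$ and its Galois action are defined over $\mathbb Q$, so $\sigma$ also identifies $\Rep_\La(\hG)$ with $\Rep_{\La'}(\hG)$, and it preserves the ${}^LG_E$-representation $V_{\{\mu\}}$.

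By Proposition \ref{transport} i) and ii), the functor $\Theta_\sigma\circ(\Psi,r)\circ\sigma^{-1}$ satisfies the hypotheses of Proposition \ref{recognize} over $\La'$. So does the $\ell'$-adic nearby cycles functor with its structure $r$. The two are therefore equivariantly isomorphic. By Proposition \ref{transport} iii), $\sigma$ takes $L_{i,j}$ to its $\ell'$-adic counterpart. The case $\ell'=\ell$ shows that the character of $L_{i,j}$ is rational, hence $\bbZ$-valued. The general case then shows that it is independent of $\ell$. \qed

\begin{rmk}\label{PZ}
For tamely ramified $p$-adic groups, \cite{HR21} works with the schemes of Pappas and Zhu \cite{PZ13}. For non-minuscule $\{\mu\}$ these differ from the v-sheaf local models, and the Main Theorem holds for them too, by the same proof. Their special fibers lie in the affine flag variety of a group over $k(\!(t)\!)$ with the same Iwahori--Weyl group and Frobenius action as $G$. Facts (N1)--(N3) hold by the references given in equal characteristic, and the minuscule case of (N4) holds by \cite{HZ}.
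\end{rmk}

\end{document}
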